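# Long time stability of packets of modes with random phases in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an FPUT chain of $N$ particles, with a cubic term allowed in the potential, at a small specific energy $\varepsilon$ independent of $N$. The initial datum is Gaussian, with random phases and an arbitrary smooth positive energy spectrum. In particular, all but a vanishing fraction of the energy may be given to the modes with wave number below a fixed $\theta_*$. We prove that the spectrum stays frozen up to times $\varepsilon^{-18/17+\delta}$, uniformly in $N\ge1/\varepsilon$. Thus the FPUT phenomenon survives the thermodynamic limit, and it outlasts the time $1/\varepsilon$ given by averaging. The proof follows the transport of the initial measure, which is controlled by large deviation estimates for the resonant energy exchange.

## 1. Introduction

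Fermi, Pasta, Ulam and Tsingou [FPU55] observed that the energy given to the long waves of a weakly anharmonic chain stays there for a very long time. For statistical mechanics the decisive question is whether this remains true when the number $N$ of particles diverges at fixed specific energy $\varepsilon$. Simulations indicate that it does, provided the initial phases are random [BLP09, BP11]. The recent survey [BCM26] describes this as the main problem of the subject, and records that no rigorous result explains the simulations in this limit.

The theorems of [BP06, BM16] require a total energy $E$ vanishing as $N\to\infty$. Bambusi and Ponno [BP26] have recently reached energies $E\ll1$ independent of $N$, for times slightly shorter than $1/E$, by recombining the integrals of the Toda lattice. They leave two questions open. The first is the thermodynamic limit, for which they expect that probabilistic tools will be needed. The second is whether the packet lives longer than the time covered by averaging. In this paper we answer both questions for Gaussian data.

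There are two obstacles. First, at positive specific energy the conservation of energy does not keep the amplitude small, and far from equilibrium there is no invariant measure to do so. Second, the time derivative of an approximate integral is a quartic polynomial containing true four-wave resonances. No normal form removes it, and estimating it by its size gives the time $1/\varepsilon$ at best.

Our argument runs as follows. The initial measure has density $e^{-Q_2}$, where $Q_2$ is the quadratic part of an approximate integral $Q$. By Liouville's theorem, as long as $Q$ has changed by less than $q$, probabilities have grown by a factor at most $e^{Cq}$. Hence the $L^q$ norm of every observable has grown by at most a constant. It is therefore enough to show, by Gaussian computations in $L^q$, that the change of $Q$ is much smaller than $q$. Here $q$ is a negative power of $\varepsilon$, so the dependence of all estimates on $q$ is essential.

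The resonant term becomes small only after an average over a long time. The main technical point is that, in a norm equivalent to the $L^q$ norm of a Gaussian polynomial, the nonlinearity acts during a time $\tau$ as an operator of size $(\varepsilon q\tau)^{1/2}$. This controls a chain of length $\varepsilon^{-15/17}$. We then join almost independent pieces of that length into a chain longer than the distance travelled by sound. The finite speed of propagation gives all larger $N$.

Several ingredients come from earlier work. The cubic correction to the energy of a packet appears in [MBC14], and through the Toda integrals in [GMMP20, BP26]. Controlling a transported measure by a modified energy is the idea behind Tzvetkov's quasi-invariance theorems [Tz15], and it is close to Yau's relative entropy method [Yau91]. The norms are those of Latała [Lat06, AW15]. The treatment of the quadratic vector field is inspired by the chaos estimates of [GP20], and by Young integration as used for KdV in [Gub12].

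We finally compare our theorem with the two closest groups of results. For data drawn from the Gibbs measure, packet energies and Toda integrals are adiabatic invariants, uniformly in $N$, for times up to order $1/\varepsilon$ [MBC14, GMMP20]. Those theorems give no information on our data, which lie in a set of Gibbs measure exponentially small in $N$. For the $\beta$-model, Vassilev and Wu [VW26] justify the first order kinetic correction when $\varepsilon$ is a negative power of $N$, up to times almost $\min(N,\varepsilon^{-4/3})$. That result is more precise than ours and can reach longer times. It relies on an expansion of the solution and does not allow a cubic term.

Section 2 states the result. Section 3 constructs $Q$, studies the transport of the measure and states the main technical estimate, which is proved in Sections 4 and 5. Section 6 passes to the thermodynamic limit. The appendices contain a lemma on Gaussian polynomials and two elementary facts.

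## 2. Main result

We describe the periodic chain by the momenta $p_j$ and the stretches $r_j$, $j\in\mathbb Z/N\mathbb Z$. The Hamiltonian and the equations of motion are
$$H=\sum_j\Big(\frac{p_j^2}2+V(r_j)\Big),\qquad \dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}).$$
We assume that $V$ is smooth and that, for some $c,C>0$,
$$V(r)=\tfrac12r^2+O(r^3)\ \ (r\to0),\qquad V(r)\ge cr^2,\qquad |V'(r)|\le C(1+V(r)).\tag{2.1}$$
This covers the $\alpha+\beta$ model $V=r^2/2+\alpha r^3/3+\beta r^4/4$ with $\beta>2\alpha^2/9$. It also covers the $\alpha$-model, once its potential is modified away from the origin to make it confining.

Let $\hat p_k,\hat r_k$ be the unitary discrete Fourier transforms. The wave numbers and the mode energies are
$$\theta_k:=\frac{\pi k}N,\qquad E_k:=\frac{|\hat p_k|^2+|\hat r_k|^2}2,\qquad k=0,\dots,N-1.$$
A *profile* is a smooth, even, $\pi$-periodic function $\sigma>0$. The initial datum is drawn from the probability measure on $\mathbb R^{2N}$
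$$d\mu:=\frac1Z\exp\Big(-\sum_k\frac{E_k}{\varepsilon\sigma(\theta_k)}\Big)\,dp\,dr .$$
So the phases are random and $\mathbb E E_k(0)=\varepsilon\sigma(\theta_k)$. The mode $k=0$ carries the total momentum and the total stretch, which are conserved. We denote by $\mu_t$ the law of the solution at time $t$, and by $\operatorname{Ent}(\mu_t|\mu):=\int\log(d\mu_t/d\mu)\,d\mu_t$ its relative entropy.

**Theorem 2.1.** *For every $\delta>0$ there exist $K\in\mathbb N$ and $\gamma,\varepsilon_0>0$, depending only on $\delta$ and $V$, such that the following holds. If*
$$0<\varepsilon<\varepsilon_0,\qquad N\ge\varepsilon^{-1},\qquad \|\sigma\|_{C^K}+\|1/\sigma\|_{C^0}\le\varepsilon^{-\gamma},\qquad |t|\le\varepsilon^{-\frac{18}{17}+\delta},$$
*then*
$$\operatorname{Ent}(\mu_t|\mu)\le\varepsilon^{2/3}N,\tag{2.2}$$
*and, for every choice of numbers $c_k\in[-1,1]$,*
$$\mathbb E\,\Big|\frac1N\sum_kc_k\Big(\frac{E_k(t)}{\varepsilon\sigma(\theta_k)}-1\Big)\Big|\le3\varepsilon^{1/3}.\tag{2.3}$$

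Choosing the $c_k$ to be suitable signs, one sees that the mean spectrum is frozen without any coarse graining:
$$\frac1N\sum_k\Big|\frac{\mathbb EE_k(t)}{\mathbb EE_k(0)}-1\Big|\le3\varepsilon^{1/3}.$$
Choosing for $c_k$ the indicator of the high modes, one gets the FPUT phenomenon.

**Corollary 2.2.** *Fix $\theta_*\in(0,\pi/2)$. Let $\sigma_0\ge0$ be smooth, even, $\pi$-periodic, of average one, and zero on $[\theta_*,\pi-\theta_*]$. Take $\sigma=\sigma_0+\varepsilon^{\gamma/2}$. Then, for $\varepsilon$ small enough and all $N\ge\varepsilon^{-1}$,*
$$\frac1{\varepsilon N}\,\mathbb E\sum_{\theta_*\le\theta_k\le\pi-\theta_*}E_k(t)\le2\varepsilon^{\gamma/2},\qquad |t|\le\varepsilon^{-\frac{18}{17}+\delta}.$$

**Remark 2.3.** There is no upper bound on $N$, so one can let $N\to\infty$ at fixed $\varepsilon$.

**Remark 2.4.** The proof needs an initial measure with a density. This is the reason for the weak background $\varepsilon^{\gamma/2}$ in Corollary 2.2. Data whose high modes are exactly at rest are not covered.

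**Remark 2.5.** What matters about the exponent $18/17$ is that it exceeds one. We do not expect it to be optimal: the simulations of [BP11] give an equipartition time of order $\varepsilon^{-9/4}$.

## 3. An approximate integral and the transport of the measure

We may assume $\delta=3\kappa$ with $\kappa\le1/100$, and $t\ge0$ by time reversal. We set
$$\Gamma:=\varepsilon^{\frac{18}{17}-2\kappa},\qquad T:=\varepsilon^\kappa/\Gamma=\varepsilon^{-\frac{18}{17}+\delta},\qquad \ell:=\varepsilon^{-\frac{15}{17}},\qquad q_0:=\varepsilon^{-\frac2{17}}.$$
We write $A\lesssim B$ if $A\le C\varepsilon^{-C\gamma}B$, with $C$ depending only on $V$ and $\delta$. Finitely many derivatives of $\sigma$ will be used, and this fixes $K$. We then choose $\gamma$, and finally $\varepsilon_0$. Thus powers of $\log(1/\varepsilon)$ are absorbed in $\lesssim$. Moreover $A\lesssim\varepsilon^aB$, with $a>0$ fixed, makes $A/B$ as small as we wish. Until Section 6.3 we assume that $U:=V-r^2/2$ has compact support.

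### 3.1 Notation

Let $n:=2N$, $v_{2j}:=\varepsilon^{-1/2}r_j$ and $v_{2j+1}:=\varepsilon^{-1/2}p_{j+1}$. On the ring $\mathbb Z/n\mathbb Z$ the equations become
$$\dot v=Dv+\varepsilon^{-1/2}D\big(\chi\,U'(\varepsilon^{1/2}v)\big),\qquad (Dv)_x:=v_{x+1}-v_{x-1},\tag{3.1}$$
where $\chi$ is the indicator of the even sites. The flow preserves Lebesgue measure. The quadratic term of (3.1) is $\varepsilon^{1/2}X_2$, with $X_2$ a multiple of $D(\chi v^2)$.

Put $\hat v(\xi):=n^{-1/2}\sum_xv_xe^{-i\xi x}$ for $\xi\in\frac{2\pi}n\mathbb Z$. Then $D$ is multiplication by $2i\sin\xi$, and $2E_k=\varepsilon(|\hat v(\theta_k)|^2+|\hat v(\theta_k+\pi)|^2)$. Regarding $\sigma$ as a Fourier multiplier, we have
$$d\mu\propto e^{-Q_2}dv,\qquad Q_2:=\tfrac12\langle v,\sigma^{-1}v\rangle .$$
The linear flow $e^{tD}$ preserves $\mu$. We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$.

Let $M_d:=\{\xi\in(\mathbb R/2\pi\mathbb Z)^d:\sum\xi_i\in\pi\mathbb Z\}$. It has two components, $M_d^0$ and $M_d^\pi$, according to the value of $\sum\xi_i$. A homogeneous polynomial is *local* if
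$$P(v)=n^{1-d/2}\sum_{\xi\in M_d}m(\xi)\,\hat v(\xi_1)\cdots\hat v(\xi_d),$$
where the sum runs over lattice points and the symbol $m$ is symmetric and smooth, with $m$ and its derivatives $\lesssim1$. In the variables $x$, this means that the kernel of $P$ is invariant under even translations and decays rapidly off the diagonal. Local vector fields are defined likewise, with one more index. Locality is preserved by composition, by differentiation along local fields, by contraction of indices and by the multipliers $\sigma^{\pm1/2}$. Differentiation along the linear flow multiplies $m$ by $i\Omega$, where
$$\Omega(\xi):=2\sum_i\sin\xi_i .$$

A *cutoff* is a real function $\varphi(x)=\sum_{|l|\le n/2}\varphi_le^{2\pi ilx/n}$ with $\sum(1+|l|)|\varphi_l|\lesssim1$. We set $P^\varphi(v):=P(\varphi v,v,\dots,v)$, using the symmetric multilinear form of $P$.

Let $(\mathcal Rv)_x:=v_{-x}$. A local polynomial is *$\mathcal R$-odd* if $P\circ\mathcal R=-P$, that is, $m(-\xi)=-m(\xi)$. In that case
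$$m(\xi)=0\quad\text{whenever $-\xi$ is a permutation of $\xi$.}\tag{3.2}$$
A vector field is *reversible* if $F\circ\mathcal R=-\mathcal RF$. The field (3.1) is reversible.

Every polynomial has a Wick expansion $P=\sum_d\langle a_d,:\!g^{\otimes d}\!:\rangle$ in the standard Gaussian vector $g=\sigma^{-1/2}v$, with symmetric tensors $a_d$. For a partition $\mathcal J$ of $\{1,\dots,d\}$, define
$$\|a\|_{\mathcal J}:=\sup\Big\{\Big|\big\langle a,\bigotimes_{B\in\mathcal J}f_B\big\rangle\Big|:\ \|f_B\|_{HS}\le1\Big\},\qquad [P]_q:=|a_0|+\sum_{d\ge1}\sum_{\mathcal J}q^{|\mathcal J|/2}\|a_d\|_{\mathcal J}.$$
Here $f_B$ is a tensor with indices in $B$, and $|\mathcal J|$ is the number of blocks. Merging blocks increases $\|a\|_{\mathcal J}$. The norm $[\cdot]_q$ is invariant under $e^{tD}$, and $[\partial_{v_x}P]_q\lesssim[P]_q$. Latała's theorem, in the form of [AW15, Theorem 1.3], gives
$$\|P\|_q\le C[P]_q\qquad(q\ge2),\tag{3.3}$$
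with $C$ depending only on the degree of $P$.

Suppose that $P=\sum_x\varphi(x)Y(v)_x$, where $Y$ is a local field of degree $d$ and $|\varphi|\lesssim1$. This includes local polynomials, with or without a cutoff. The tensors $a_{d'}$, $d'\ge1$, then have Hilbert–Schmidt norm $\lesssim n^{1/2}$. By Schur's test their other partition norms are $\lesssim1$. Hence
$$[P-\mathbb EP]_q\lesssim(nq)^{1/2}+q^{d/2},\qquad|\mathbb EP|\lesssim n,\tag{3.4}$$
and $\mathbb EP=0$ if $d$ is odd.

### 3.2 The approximate integral

**Lemma 3.1.** *There is a local cubic polynomial $Q_3=Q_3\circ\mathcal R$ such that $Q:=Q_2+\varepsilon^{1/2}Q_3$ satisfies*
$$\dot Q=\varepsilon S+\varepsilon^{3/2}S_5+R .\tag{3.5}$$
*Here $S$ and $S_5$ are local, of degrees $4$ and $5$, with symbols independent of $n$. The polynomial $S$ is $\mathcal R$-odd, and $|R|\lesssim\varepsilon^2\sum_xv_x^6$ when $\varepsilon^{1/2}|v|_\infty\le1$.*

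*Proof.* The symbol of $\langle\sigma^{-1}v,X_2\rangle$ is a real multiple of $i\sum_if(\xi_i)$, where
$$f(\xi):=\frac{\sin\xi}{\sigma(\xi)}=\sum_{l\ge1\text{ odd}}f_l\sin l\xi .$$
If $\xi_1+\xi_2+\xi_3=0$, then $\sum_i\sin l\xi_i=-4\prod_i\sin(l\xi_i/2)$. Therefore, on $M_3^0$,
$$\frac{\sum_if(\xi_i)}{\sum_i\sin\xi_i}=\sum_lf_l\prod_{i=1}^3\frac{\sin(l\xi_i/2)}{\sin(\xi_i/2)},$$
which is smooth and even. The shift $\xi_i\mapsto\xi_i+\pi$ exchanges $M_3^0$ and $M_3^\pi$ and preserves the left-hand side. A multiple of this quotient is thus the symbol of a polynomial $Q_3$ which cancels the cubic terms of $\dot Q$. Taylor's formula and Hölder's inequality give (3.5). Finally, $S$ is $\mathcal R$-odd because $Q$ is $\mathcal R$-invariant and (3.1) is reversible. ∎

We shall also use the variable
$$w=\Psi(v):=v+\varepsilon^{1/2}B(v),\qquad B:=\tfrac13\sigma\nabla Q_3 .$$
It satisfies $Q_2(w)=Q(v)+\varepsilon Q_2(B(v))$. On the cube $\mathcal C:=\{|v|_\infty<\varepsilon^{-2/5}\}$, the matrix $\Psi'-1$ has norm $\lesssim\varepsilon^{1/10}$, both for the sup norm and for the Euclidean norm. So $\Psi$ is injective there. On $\mathcal C$ we define
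$$\Theta:=\varepsilon^{1/2}|Q_3|+\varepsilon Q_2(B)+|\log\det\Psi'| .$$

### 3.3 Transport of the measure

We consider pairs $(n,q)$ with
$$q_0\le q\le\varepsilon^{-\frac5{17}-\kappa},\qquad n\lesssim\varepsilon^{-\frac{13}{17}}q .\tag{3.6}$$
Let $t_*=t_*(q)$ be the first time $t\ge0$ at which one of the inequalities
$$|v(t)|_\infty<\varepsilon^{-2/5},\qquad\Theta(v(t))<q,\qquad|Q(v(t))-Q(v(0))|<q\tag{3.7}$$
fails. For a random variable $Y$ we put $\|Y\|_{q,t}:=\|\mathbf 1_{\{t<t_*\}}Y\|_q$, which is nonincreasing in $t$.

**Lemma 3.2.** *Assume (3.6).*

*(i) For every measurable function $Z$, both $\|Z(v(t))\|_{q,t}$ and $\|Z(w(t))\|_{q,t}$ are at most $e^4\|Z\|_q$.*

*(ii) Let $T'\le T$. If $\|\varepsilon\int_0^tS(v(s))ds\|_{q,t}\lesssim\varepsilon^\kappa q$ for all $t\le T'$, then $\mu(t_*\le T')\le e^{-q}$.*

*Proof.* For $t<t_*$ we have $|Q_2(v(t))-Q_2(v(0))|\le3q$. Liouville's theorem then gives, for $Z\ge0$,
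$$\mathbb E\big[\mathbf 1_{\{t<t_*\}}Z(v(t))\big]\le e^{3q}\,\mathbb E\big[\mathbf 1_{\mathcal C\cap\{\Theta<q\}}Z\big].\tag{3.8}$$
On $\mathcal C$ we also have $e^{-Q_2(v)}dv\le e^{\Theta}e^{-Q_2(w)}dw$. Applying these inequalities to $|Z|^q$ proves (i).

For (ii), note that $\log\det\Psi'$ differs from $\varepsilon^{1/2}\operatorname{tr}B'(v)$ by $\lesssim\varepsilon\sum v_x^2$. By (3.3), (3.4) and (3.6),
$$\|\mathbf 1_{\mathcal C}\Theta\|_q\lesssim\varepsilon^{1/2}\big((nq)^{1/2}+q^{3/2}\big)+\varepsilon(n+q^2)\lesssim\varepsilon^{2/17}q .$$
Markov's inequality gives $\mu(\mathcal C\cap\{\Theta\ge q/2\})\le e^{-5q}$. Since $q\le\varepsilon^{-1/3}$, the Gaussian tail bound gives $\mu(|v|_\infty\ge\varepsilon^{-2/5}/2)\le e^{-5q}$. In the same way,
$$\|\mathbf 1_{\mathcal C}(\varepsilon^{3/2}S_5+R)\|_q\lesssim\varepsilon^{3/2}\big((nq)^{1/2}+q^{5/2}\big)+\varepsilon^2(n+q^3)\lesssim\Gamma q .$$
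By (3.5), part (i) and the hypothesis, it follows that $\|Q(v(t))-Q(v(0))\|_{q,t}\le q/20$ for $t\le T'$.

Take a time grid of step $\varepsilon^{20}$. Up to $t_*$, the three quantities in (3.7) have Lipschitz constants at most $\varepsilon^{-10}$. So, if $0<t_*\le T'$, one of them exceeds half of its threshold at the last grid point before $t_*$. By (3.8) and Markov's inequality, at a given grid point this has probability at most $2e^{-2q}+10^{-q}$. There are at most $\varepsilon^{-22}$ grid points, and $\mu(t_*=0)\le2e^{-5q}$. Since $q\ge q_0$, the claim follows. ∎

The next theorem is the main technical estimate.

**Theorem 3.3.** *Let $\ell\le n\lesssim\ell$ and $q_0\le q\le\varepsilon^{-5/17-\kappa}$. For every cutoff $\varphi$,*
$$\Big\|\varepsilon\int_0^tS^\varphi(v(s))\,ds\Big\|_{q,t}\lesssim\ell\,\Gamma q,\qquad t\le\ell .\tag{3.9}$$
*Moreover $\mu(t_*\le\ell)\le e^{-q}$.*

These pairs $(n,q)$ satisfy (3.6). So the last assertion follows from (3.9) with $\varphi=1$ and Lemma 3.2(ii).

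## 4. Averages along the linear flow

**Lemma 4.1.** *Let $P$ be local and $\mathcal R$-odd, of degree $2$ or $4$. For every cutoff $\varphi$, every interval $J$ with $|J|\le n$ and every $q\ge2$,*
$$\Big[\int_JP^\varphi\circ e^{tD}\,dt\Big]_q\lesssim|J|^{1/2}\Big((nq)^{1/2}+q^2+q|J|^{1/4}\Big).$$

*Proof.* We have $\mathbb EP^\varphi=\sum_x\varphi(x)b_x$, where $b_x$ is $2$-periodic and $b_{-x}=-b_x$. So $\mathbb EP^\varphi=0$, and the case $|J|\le1$ follows from (3.4).

Let $|J|\ge1$. It suffices to treat $\varphi=e^{i\eta x}$, $\eta=2\pi l/n$, with the loss of a factor $1+|l|$. Define on $M_d$
$$\omega:=\frac{|J|}{1+|J||\Omega|},\qquad\rho:=1+|m|\,\omega .$$
In the Fourier basis, the top degree tensor of the integral is supported where $\xi':=(\xi_1+\eta,\xi_2,\dots,\xi_d)$ belongs to $M_d$. Since $|\eta||J|\le2\pi|l|$, its entries are $\lesssim(1+|l|)n^{1-d/2}\rho(\xi')$. It is therefore enough to bound the partition norms of the nonnegative tensor $n^{1-d/2}\rho$. As $|J|\le n$, the function $\rho$ changes by a factor $\lesssim1$ over distances $O(1/n)$. Hence lattice averages of $\rho^2$ are bounded by integrals.

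*Degree two.* By (3.2), $m$ vanishes on $M_2^0$. On $M_2^\pi$ we have $\Omega=4\sin\xi_1$, and $m$ vanishes at $(0,\pi)$ and $(\pi,0)$. So $|m|\lesssim|\Omega|$ and $\rho\lesssim1$. The contribution to $[\cdot]_q$ is $\lesssim(nq)^{1/2}+q$.

This also covers the quadratic Wick component of a quartic $P$. Its symbol is a multiple of the lattice average over $\zeta$ of $\sigma(\zeta)m(\xi_1+\eta,\xi_2,\zeta,-\zeta)$, which is symmetric and odd as a function of $\xi'\in M_2$. The contractions involving the first index add an error $\lesssim|\eta|$, whose time integral is $\lesssim|l|$.

*Degree four.* On $M_4^0$ we have
$$\Omega=8\sin\frac{\xi_1+\xi_2}2\,\sin\frac{\xi_1+\xi_3}2\,\sin\frac{\xi_2+\xi_3}2 .$$
The three arguments are local coordinates, and by (3.2) the symbol vanishes whenever one of the factors does. So again $|m|\lesssim|\Omega|$ and $\rho\lesssim1$.

The true resonances lie in $M_4^\pi$. There we claim that
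$$|m|^2\lesssim\Omega^2+\Delta,\qquad\Delta:=|\cos\xi_2-\cos\xi_4|+|\cos\xi_3-\cos\xi_4| .\tag{4.1}$$
If $\Delta=0$, then $(\xi_2,\xi_3,\xi_4)$ is a permutation of $(\zeta,\zeta,-\zeta)$ or of $(\zeta,\zeta,\zeta)$. In these two cases $\Omega$ equals $4\sin\zeta$ and $4\sin\zeta\,(3-2\sin^2\zeta)$ respectively. So $\Omega^2+\Delta$ vanishes only at $(\pi,0,0,0)$ and $(0,\pi,\pi,\pi)$, and $m$ vanishes at both points by (3.2).

By compactness and the shift by $\pi$, it remains to prove (4.1) near the first point. Let $\lambda:=\max_{i\ge2}|\xi_i|$, so that $|m|\lesssim\lambda$. If $\Delta\ge\lambda^2/100$ we are done. Otherwise $|\xi_i|\ge0.9\lambda$ for $i=2,3,4$, and hence $|\xi_2+\xi_3+\xi_4|\ge0.8\lambda$. Since $\Omega=4(\xi_2+\xi_3+\xi_4)+O(\lambda^3)$, we get $|\Omega|\ge\lambda$. This proves (4.1).

Now fix $\xi_1$ and eliminate $\xi_4$. Then $2\Delta=|\partial_{\xi_2}\Omega|+|\partial_{\xi_3}\Omega|$, and (4.1) gives $\rho^2\lesssim1+\Delta\omega^2$. In each of the variables $\xi_2,\xi_3$, the function $\Omega$ is a trigonometric polynomial of degree at most one. Taking $\Omega$ as integration variable on its arcs of monotonicity, we find
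$$\sup_{\xi_1}\iint\rho^2\,d\xi_2\,d\xi_3\lesssim|J| .$$
On each component of $M_4$, the last three indices determine the first. So the norm for the partition $\{1\},\{2,3,4\}$ is $\lesssim|J|^{1/2}$. By symmetry and merging, the same holds for every partition containing a singleton. The Hilbert–Schmidt norm is $\lesssim(n|J|)^{1/2}$.

Only the partitions into two pairs remain. The corresponding matrix is block diagonal with respect to $s=\xi_1+\xi_2$. In a block of $M_4^\pi$,
$$\Omega=4\sin\tfrac s2\,\cos\big(\xi_1-\tfrac s2\big)+4\cos\tfrac s2\,\cos\big(\xi_3-\tfrac{\pi-s}2\big).$$
One of the two amplitudes has modulus at least $2$, so the set $\{|\Omega|\le\nu\}$ has area $O(\nu^{1/2})$. Thus $\iint\rho^2d\xi_1d\xi_3\lesssim|J|^{3/2}$, and each block has Hilbert–Schmidt norm $\lesssim|J|^{3/4}$. Adding the contributions of all partitions proves the lemma. ∎

## 5. Estimate of the nonlinear corrections

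In this section $n$ and $q$ are as in Theorem 3.3. In particular $\varepsilon n\le1$. We set
$$\tau:=\frac{\varepsilon^\kappa}{\varepsilon q}\in[1,\ell],\qquad\Lambda:=(nq)^{1/2}+q^2+q\tau^{1/4}.$$

We pass to the variable $w$ by iterating $v=w-\varepsilon^{1/2}B(v)$ and expanding $U'$. On $\mathcal C$ each order gains a factor $\lesssim\varepsilon^{1/10}$. Stopping at degree $300$ we obtain, for $v\in\mathcal C$,
$$\dot w=Dw+F(w)+O(\varepsilon^{20}),\qquad S^\varphi(v)=\tilde S(w)+O(\varepsilon^{20}),\tag{5.1}$$
where the first error is measured in the sup norm and
$$F=\sum_{d=2}^{300}\varepsilon^{(d-1)/2}F_d,\qquad\tilde S=S^\varphi+\sum_{d=5}^{300}\varepsilon^{(d-4)/2}\tilde S_d .$$
The $F_d$ are local reversible fields of degree $d$, and the $\tilde S_d$ obey (3.4). The quadratic field is
$$F_2(w)=X_2(w)+B'(w)Dw-DB(w).\tag{5.2}$$
By Lemma 3.1, the time derivative of $Q_2(w)$ has no cubic term, that is,
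$$\langle\sigma^{-1}w,F_2(w)\rangle=0 .\tag{5.3}$$
This identity is the reason for using $w$.

In the interaction picture, $F$ acts on polynomials by
$$(\mathcal A(t)P)(a):=\big\langle\nabla P(a),\,e^{-tD}F(e^{tD}a)\big\rangle .$$

**Lemma 5.1.** *Let $|J|\le\tau$, and let the degree of $P$ be bounded in terms of $\delta$. Then*
$$\Big[\int_J\mathcal A(t)P\,dt\Big]_q\lesssim(\varepsilon q)^{1/2}\min\big(|J|,|J|^{1/2}\big)\,[P]_q .$$

*Proof.* We apply Lemma A.1 to the Wick components of $Y_d:=\int_Je^{-tD}F_d\circ e^{tD}dt$, written in the variable $g=\sigma^{-1/2}a$. The Gaussian divergence $\operatorname{div}_\mu Y=\langle\sigma^{-1}a,Y\rangle-\operatorname{div}Y$ has mean zero and commutes with the linear flow. The divergences of different Wick components are orthogonal.

*The fields with $d\ge3$.* By Schur's test, all the operators $A^{(c)}$ of Lemma A.1 have norm $\lesssim|J|$. They contribute $\lesssim(\varepsilon q)^{(d-1)/2}|J|\le\varepsilon q|J|$, which is admissible because $\varepsilon q|J|\le1$.

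By (3.4), $\|\operatorname{div}_\mu Y_d\|_2\lesssim n^{1/2}|J|$. For $d\ge4$ this contributes $\lesssim\varepsilon^{3/2}n^{1/2}|J|\le\varepsilon|J|$. For $d=3$, the polynomial $\operatorname{div}_\mu F_3$ is a sum of local $\mathcal R$-odd polynomials of degrees $4$ and $2$. Lemma 4.1 with $q=2$ then improves the bound to $n^{1/2}\min(|J|,|J|^{1/2})$. This suffices, since $\varepsilon n^{1/2}\le\varepsilon^{1/2}$.

*The quadratic field.* The vector $\mathbb EF_2$ is $2$-periodic, so it vanishes by reversibility. Hence $Y_2$ has a single Wick component, with tensor $A_{k,ij}$. By (5.3),
$$A_{k,ij}+A_{i,jk}+A_{j,ki}=0 .$$
It follows that $\operatorname{div}_\mu Y_2=0$ and $A^{(1)}=-\frac12(A^{(0)})^*$. It remains to prove that $\|A^{(0)}\|\lesssim\min(|J|,|J|^{1/2})$. Schur's test gives the bound $|J|$, so let $|J|\ge1$.

Denote the input frequencies by $\xi_1,\xi_2$ and the output frequency by $\xi$. Shifting all three by $\pi$ if necessary, we may assume $\xi=\xi_1+\xi_2$. With $|\cdot|$ the distance to $2\pi\mathbb Z$, the phase $\Omega=2(\sin\xi_1+\sin\xi_2-\sin\xi)$ satisfies
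$$|\Omega|=8\big|\sin\tfrac\xi2\sin\tfrac{\xi_1}2\sin\tfrac{\xi_2}2\big|\ge c\,|\xi|^2\min(|\xi_1|,|\xi_2|).$$
By (5.2), the symbol of $F_2$ is $\lesssim|\xi|+|\Omega|$. Different rows have disjoint supports, and therefore
$$\|A^{(0)}\|^2\lesssim\sup_\xi\frac1n\sum_{\xi_1}\big(|\xi|^2+\Omega^2\big)\min\big(|J|,|\Omega|^{-1}\big)^2\lesssim1+\frac{|J|^2}n+|J|\lesssim|J| .\qquad∎$$

Fix $\tau'\le\tau$. For $0\le t\le\tau'$ we define the polynomials
$$P_0(t):=\int_t^{\tau'}\tilde S\circ e^{sD}\,ds,\qquad P_{j+1}(t):=\int_t^{\tau'}\mathcal A(s)P_j(s)\,ds .$$

**Lemma 5.2.** *For $j\le M:=\lceil40/\kappa\rceil$,*
$$\Lambda_j:=\sup_{s\ne t}\frac{[P_j(t)-P_j(s)]_q}{|t-s|^{1/2}}\lesssim\varepsilon^{j\kappa/2}\Lambda .$$

*Proof.* For $j=0$, the term $S^\varphi$ is covered by Lemma 4.1. By (3.4), the remaining terms of $\tilde S$ have norm
$$\lesssim(\varepsilon q)^{1/2}\big((nq)^{1/2}+q^2\big)+\varepsilon n\lesssim\tau^{-1/2}\Lambda .$$
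So $\Lambda_0\lesssim\Lambda$.

For an interval $I$, let $t_I$ be its left endpoint and $\mathcal A_I:=\int_I\mathcal A(s)ds$. Divide $J\subset[0,\tau']$ dyadically, and let $I^+$ be the parent of $I$. Telescoping the Riemann sums gives
$$\int_J\mathcal A(s)P_j(s)\,ds=\mathcal A_JP_j(t_J)+\sum_{i\ge1}\ \sum_{|I|=2^{-i}|J|}\mathcal A_I\big(P_j(t_I)-P_j(t_{I^+})\big).$$
Since $P_j(\tau')=0$, we have $[P_j(t)]_q\le\tau^{1/2}\Lambda_j$. By Lemma 5.1 the norm of the integral is
$$\lesssim(\varepsilon q)^{1/2}\Lambda_j\Big((\tau|J|)^{1/2}+|J|\sum_{i\ge1}\min\big(1,(2^{-i}|J|)^{1/2}\big)\Big)\lesssim(\varepsilon q\tau)^{1/2}\Lambda_j|J|^{1/2},$$
because the last sum is $O(\log(2+\tau))$. Since $\varepsilon q\tau=\varepsilon^\kappa$, the lemma follows by induction. ∎

*End of the proof of Theorem 3.3.* Fix $t_0\ge0$ and work on the event $\{t_0+\tau'<t_*\}$. Put $a(s):=e^{-sD}w(t_0+s)$ and $P:=\sum_{j\le M}P_j$. By (5.1), the derivative of $P(s)(a(s))$ telescopes:
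$$\frac d{ds}P(s)(a(s))=-\tilde S(w(t_0+s))+\big(\mathcal A(s)P_M(s)\big)(a(s))+\big\langle\nabla P(s)(a(s)),\,e^{-sD}O(\varepsilon^{20})\big\rangle .$$
We integrate over $[0,\tau']$ and use $P(\tau')=0$. Each polynomial evaluated along the solution is estimated by Lemma 3.2(i) and (3.3).

By Lemma 5.2, $P(s)$ and its partial derivatives have norm $\lesssim\tau^{1/2}\Lambda$. By Lemma 5.1 with $|J|\to0$, we have $[\mathcal A(s)P_M(s)]_q\lesssim\varepsilon^{20}\tau^{1/2}\Lambda$. As $n,\tau\le\varepsilon^{-1}$, the integrals of the last two terms are negligible, and
$$\Big\|\int_{t_0}^{t_0+\tau'}S^\varphi(v(s))\,ds\Big\|_{q,\,t_0+\tau'}\lesssim\tau^{1/2}\Lambda .$$
We split $[0,t]$ into at most $2\ell/\tau$ such intervals. The left-hand side of (3.9) is then
$$\lesssim\varepsilon\ell\tau^{-1/2}\Lambda=\ell q\Big(\varepsilon^{\frac32-\frac\kappa2}n^{\frac12}+\varepsilon^{-\frac\kappa2}(\varepsilon q)^{\frac32}+\varepsilon^{1-\frac\kappa4}(\varepsilon q)^{\frac14}\Big).$$
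Since $n\lesssim\varepsilon^{-15/17}$ and $\varepsilon q\le\varepsilon^{12/17-\kappa}$, each of the three terms in the bracket is $\lesssim\Gamma$. ∎

## 6. Estimates on the dynamics of long chains

From now on we regard a solution on a ring as a periodic solution on $\mathbb Z$. We set
$$n_1:=2\lceil\varepsilon^{-18/17}\rceil,\qquad q_1:=\lceil\varepsilon^{-5/17}\rceil .$$
If $\check\sigma$ denotes the Fourier coefficients of $\sigma$, the covariance of $\mu$ is
$$\mathbb E\,v_xv_y=\sum_{j\in\mathbb Z}\check\sigma(x-y+jn),\qquad|\check\sigma(x)|\lesssim(1+|x|)^{-K}.\tag{6.1}$$

### 6.1 Chains of length at most $n_1$

**Lemma 6.1.** *If $\varepsilon^{-1}\le n\le n_1$, then $\mu(t_*(q_1)\le T)\le e^{-q_1}$.*

*Proof.* The pair $(n,q_1)$ satisfies (3.6). Take a partition of unity on the ring made of at most $n/\ell$ functions $\varphi_b$. We require each of them to be supported in an interval of length at most $4\ell$ and to have differences of order $j$ bounded by $C_j\ell^{-j}$, the intervals being equally spaced. Let $I_b$ be the neighbourhood of radius $(c_0+2)\ell$ of the $b$-th interval, with $c_0$ as in Lemma B.1. Fix an even integer $n_0\le C\ell$ with $n_0\ge2|I_b|$ for all $b$. Each $I_b$ embeds in the ring of length $n_0$, and there $\varphi_b$ is a cutoff.

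Fix $s\le\ell$. Let $v^b(\cdot)$ be the solution on $\mathbb Z$ with initial datum $\mathbf 1_{I_b}v$, and define
$$Z_b(v):=\min\Big\{\varepsilon^{-10},\ \Big|\varepsilon\int_0^sS^{\varphi_b}(v^b(s'))\,ds'\Big|\Big\}.$$
This depends only on the restriction of $v$ to $I_b$. On either ring, of length $n$ or $n_0$, the solution with initial datum $v\in\mathcal C$ satisfies
$$\Big|\varepsilon\int_0^sS^{\varphi_b}(v(s'))\,ds'\Big|=Z_b(v)+O(\varepsilon^{10}).\tag{6.2}$$
Indeed, conservation of energy bounds both solutions by $\varepsilon^{-1}$ in the sup norm, so the truncation at $\varepsilon^{-10}$ is inactive. By Lemma B.1, they differ by $O(\varepsilon^{-1}e^{-\ell})$ within distance $\ell$ of the support of $\varphi_b$. The other sites contribute a negligible amount, by the decay of the kernel of $S$.

Consider first the ring of length $n_0$. For $1\le j\le2q_1$, apply Theorem 3.3 with $q=(q_0+j)\log^2\varepsilon$. The event $\{t_*\le\ell\}$ contributes at most $\varepsilon^{-10}e^{-q/j}$ to the $L^j$ norm of $Z_b$. So (6.2) gives
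$$\|Z_b\|_j\lesssim\ell\,\Gamma\,(q_0+j),\qquad1\le j\le2q_1 .$$
Let $\mathbf e_b$ be independent standard exponential variables. Up to the order $2q_1$, the moments of $Z_b$ are bounded by those of $\lambda(q_0+\mathbf e_b)$, for some $\lambda\lesssim\ell\Gamma$. Expanding the power of the sum, we find that independent variables with the laws of the $Z_b$ satisfy
$$\Big\|\sum_bZ_b\Big\|_{2q_1}\le\lambda\Big\|\sum_b(q_0+\mathbf e_b)\Big\|_{2q_1}\lesssim\ell\,\Gamma\Big(\frac n\ell\,q_0+q_1\Big)\lesssim\ell\,\Gamma q_1 .\tag{6.3}$$

We return to the ring of length $n$. Split the $I_b$ into a bounded number of families, so that the intervals of one family are at mutual distance at least $\ell$. Compare the joint law of the restrictions of $v$ to the intervals of a family with the product of their laws on the ring of length $n_0$. By (6.1), the covariances differ entrywise by $\lesssim\ell^{-K}$, and both are bounded below by $\min\sigma$. Lemma B.2 and (6.3) therefore give $\|\sum_bZ_b\|_{q_1}\lesssim\ell\,\Gamma q_1$.

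Finally, split $[0,t]$, with $t\le T$, into at most $2T/\ell$ intervals of length at most $\ell$. At the start of each interval we use $S=\sum_bS^{\varphi_b}$, then (6.2), then Lemma 3.2(i). This yields
$$\Big\|\varepsilon\int_0^tS(v(s))\,ds\Big\|_{q_1,t}\lesssim T\,\Gamma q_1=\varepsilon^\kappa q_1 ,$$
and Lemma 3.2(ii) concludes the proof. ∎

### 6.2 Chains of arbitrary length

**Lemma 6.2.** *For all $N\ge\varepsilon^{-1}$, all $t\le T$ and all $x$,*
$$\mathbb EQ_2(v(t))\le N\big(1+9\varepsilon^{12/17}\big),\qquad\|v_x(t)\|_4\lesssim T^{1/2},\qquad\mu\Big(\sup_{s\le T}|v_x(s)|\ge2\varepsilon^{-2/5}\Big)\le\varepsilon^{50}.$$

*Proof.* The local energy $h_j:=p_j^2/2+V(r_j)$ satisfies $\dot h_j=V'(r_j)p_{j+1}-V'(r_{j-1})p_j$, and $|V'(r)|\le C|r|$. So $\sum_je^{-|j|/T}h_j$ grows by at most a constant factor up to time $T$. Together with translation invariance, this proves the second estimate.

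If $n\le n_1$, the third estimate follows from Lemma 6.1. Moreover $Q_2$ changes by at most $3q_1$ on $\{t_*>T\}$, while $Q_2(v(t))\lesssim Q_2(v(0))$ always holds, by conservation of energy. Since $\mathbb EQ_2(v(0))=N$, we obtain
$$\mathbb EQ_2(v(t))\le N+4q_1\le N(1+8\varepsilon^{12/17}).$$

Let $n>n_1$. By (6.1) and Lemma B.2, the data on the rings of lengths $n$ and $n_1$ can be coupled so that they coincide for $|x|\le n_1/4$, outside an event of probability $\varepsilon^{100}$. Recall that $T\le\varepsilon^\delta n_1$. By Lemma B.1, off that event and for $|x|\le n_1/8$, the supremum over $t\le T$ of the difference of the two solutions has $L^4$ norm at most $e^{-n_1/20}$. This gives the third estimate. By translation invariance,
$$N^{-1}\mathbb EQ_2(v(t))=\tfrac12\,\mathbb E\sum_{x=0,1}v_x(t)\,(\sigma^{-1}v(t))_x .$$
By the coupling, the second estimate and the decay of the kernel of $\sigma^{-1}$, the values of this quantity on the two rings differ by at most $\varepsilon$. This gives the first estimate. ∎

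### 6.3 General potentials

Let $V$ now satisfy only (2.1). Take $\tilde V:=r^2/2+\psi U$, where $\psi\in C_c^\infty$, $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Lemma 6.2 applies to $\tilde V$. A tilde will denote the solution for $\tilde V$ with the same initial datum.

**Lemma 6.3.** *For all $N\ge\varepsilon^{-1}$, all $t\le T$ and all $x$, one has $\mathbb E|v_x(t)-\tilde v_x(t)|^2\lesssim\varepsilon^3$.*

*Proof.* Let $L:=\lceil\varepsilon^{-12}\rceil$. By Lemma 6.2, outside an event of probability $\varepsilon^{30}$ we have $|\tilde r_j|,|\tilde p_j|\le1/2$ for $|j|\le L$ and $t\le T$. We work off that event. Then both $r$ and $\tilde r$ solve
$$\ddot r_j=V'(r_{j+1})-2V'(r_j)+V'(r_{j-1}),\qquad|j|<L .$$
By (2.1), $|V'(r)-V'(r')|\le C(1+V(r))\min(1,|r-r'|)$ whenever $|r'|\le1$. Set
$$W(t):=1+\sum_{|j|\le L}V(r_j(t)),\qquad y(t):=e^{-L}+\max_{|j|<L}e^{-|j|}|r_j(t)-\tilde r_j(t)| .$$
Then
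$$y(t)\le z(t):=e^{-L}+C\int_0^t(t-s)W(s)y(s)\,ds .$$
The function $u:=\dot z/z\ge0$ satisfies $u(0)=0$ and $\dot u+u^2\le CW$. Integrating and using the Cauchy–Schwarz inequality, we get
$$\log z(T)\le-L+\Big(CT\int_0^TW\,dt\Big)^{1/2}.$$
Conservation of energy and translation invariance give $\mathbb Eh_0(t)=\mathbb Eh_0(0)\lesssim\varepsilon$, and so $\mathbb EW\le CL$. By Markov's inequality, $CT\int_0^TW\,dt\le L^2/4$ except with probability $O(T^2/L)$. Hence, on an event $G$ with $\mu(G^c)\le\varepsilon^9$,
$$|r_0-\tilde r_0|+|p_0-\tilde p_0|\le e^{-L/3},\qquad t\le T .$$
The bound on the momentum is obtained by integrating its equation.

It remains to bound the energy on $G^c$. The expectations of $h_0$ and $\tilde h_0$ are constant in time. Initially they differ by $O(\varepsilon^{10})$, because $V$ grows at most exponentially. On $G$, the variables $h_0(t)$ and $\tilde h_0(t)$ also differ by $O(\varepsilon^{10})$. Therefore, by Lemma 6.2,
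$$\mathbb E[\mathbf 1_{G^c}h_0(t)]\le\mathbb E[\mathbf 1_{G^c}\tilde h_0(t)]+O(\varepsilon^{10})\lesssim\varepsilon T\varepsilon^{9/2}\le\varepsilon^4 .$$
The lemma follows from $V,\tilde V\ge cr^2$ and translation invariance. ∎

*End of the proof of Theorem 2.1.* By Liouville's theorem,
$$\operatorname{Ent}(\mu_t|\mu)=\mathbb E\big[Q_2(v(t))-Q_2(v(0))\big].$$
Conservation of energy gives $\mathbb Ev_x(t)^2+\mathbb E\tilde v_x(t)^2\lesssim1$. By Lemma 6.3, replacing $v(t)$ with $\tilde v(t)$ changes the right-hand side by $\lesssim\varepsilon^{3/2}N$. Lemma 6.2 now gives (2.2), since $12/17>2/3$.

To prove (2.3) we may assume $c_k=c_{N-k}$, because $E_k=E_{N-k}$. Let $Y:=\sum_kc_k\big(E_k/(\varepsilon\sigma(\theta_k))-1\big)$. For $|\lambda|\le1/2$,
$$\int e^{\lambda Y}d\mu=\prod_k\frac{e^{-\lambda c_k}}{1-\lambda c_k}\le e^{\lambda^2N}.$$
The entropy inequality with $\lambda=\varepsilon^{1/3}$ then gives
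$$\lambda\int|Y|\,d\mu_t\le\operatorname{Ent}(\mu_t|\mu)+\log\int e^{\lambda|Y|}d\mu\le2\varepsilon^{2/3}N+\log2\le3\varepsilon^{2/3}N .$$
This is (2.3). ∎

## Appendices

### A. Derivatives of Gaussian polynomials along vector fields

Let $g$ be a standard Gaussian vector. Consider a vector field
$$Y_k(g)=\sum A_{k,i_1\dots i_e}:\!g_{i_1}\cdots g_{i_e}\!:\,,\qquad e\ge0,$$
with $A$ symmetric in its last $e$ indices. For $0\le c<e$, regard $A$ as an operator from tensors in its last $e-c$ indices to tensors in its first $c+1$ indices. Let $A^{(c)}$ be this operator followed by symmetrization. Put $\operatorname{div}_\mu Y:=\langle g,Y\rangle-\operatorname{div}Y$.

**Lemma A.1.** *For every polynomial $P$ and every $q\ge2$,*
$$\big[\langle\nabla P,Y\rangle\big]_q\le C\Big(\sum_{c<e}q^{(e-c-1)/2}\|A^{(c)}\|+\|\operatorname{div}_\mu Y\|_2\Big)[P]_q ,$$
*where $C$ depends only on $e$ and on the degree of $P$.*

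*Proof.* Let $P=\langle a,:\!g^{\otimes d}\!:\rangle$. By the multiplication formula for Wick products, $\langle\nabla P,Y\rangle$ is a linear combination, with bounded coefficients, of Wick polynomials with tensors $b_c$, $0\le c\le\min(e,d-1)$. The tensor $b_c$ is obtained by contracting $c+1$ indices of $a$ with the first $c+1$ indices of $A$. Since $a$ is symmetric, $A$ may be symmetrized in those indices. Symmetrizing $b_c$ does not increase $\sum_{\mathcal J}q^{|\mathcal J|/2}\|b_c\|_{\mathcal J}$.

Let $c<e$, and let $\mathcal J$ be a partition of the indices of $b_c$. Merge all the blocks containing one of the $e-c$ free indices of $A$. This lowers the number of blocks by at most $e-c-1$. Applying $A^{(c)}\otimes1$ to the test tensor of the merged block, we obtain
$$\|b_c\|_{\mathcal J}\le\|A^{(c)}\|\,\|a\|_{\mathcal J'}$$
for a partition $\mathcal J'$ with $|\mathcal J'|\ge|\mathcal J|-(e-c-1)$.

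If $c=e$, we use the full symmetrization $\operatorname{Sym}A$ as the test tensor of one additional block. Since $\operatorname{div}_\mu Y=\langle\operatorname{Sym}A,:\!g^{\otimes(e+1)}\!:\rangle$, we have $\|\operatorname{Sym}A\|_{HS}\le\|\operatorname{div}_\mu Y\|_2$. ∎

### B. Two elementary lemmas

**Lemma B.1.** *If $V''$ is bounded, there is $c_0=c_0(V)$ such that any two bounded solutions of (3.1) on $\mathbb Z$ satisfy*
$$|v_x(t)-v'_x(t)|\le e^{c_0t}\sum_ye^{-|x-y|}\,|v_y(0)-v'_y(0)| .$$

*Proof.* The field (3.1) couples nearest neighbours, with a Lipschitz constant independent of $\varepsilon$. Apply Gronwall's lemma to $\sum_ye^{-|x-y|}|v_y(t)-v'_y(t)|$. ∎

**Lemma B.2.** *Let $\nu,\nu'$ be centered Gaussian measures with covariances $\Sigma,\Sigma'$. Suppose that $\eta:=\|\Sigma'^{-1/2}(\Sigma-\Sigma')\Sigma'^{-1/2}\|_{HS}\le1/2$. Then their total variation distance is at most $\eta$, and $\|Z\|_{L^q(\nu)}\le2\|Z\|_{L^{2q}(\nu')}$ for all $Z$ and all $q\ge1$.*

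*Proof.* Let $\lambda_i$ be the eigenvalues of the matrix defining $\eta$. Then
$$\int\Big(\frac{d\nu}{d\nu'}\Big)^2d\nu'=\prod_i(1-\lambda_i^2)^{-1/2}\le1+\eta^2 .$$
Both claims follow from the Cauchy–Schwarz inequality. ∎
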